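\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\id}{id}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
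\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}

\title{Stability of polarized dynamical systems\\ and applications to isotriviality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a polarized endomorphism of an integral projective variety determines a GIT-stable point, whatever the singularities, the automorphism group and the characteristic may be. It follows that polarized dynamical systems have quasi-projective coarse moduli spaces over $\bZ$. We apply this to a question of Petsche, Szpiro and Tepper on isotriviality over function fields. A system is isotrivial exactly when a natural height vanishes. For smooth varieties of non-zero Euler number in characteristic $0$, this happens exactly when the system has potentially smooth reduction everywhere.
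\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

In this article we construct moduli spaces for polarized dynamical systems (Theorem~\ref{thm:moduli}) and use them to decide when such a system over a function field is isotrivial (Theorems~\ref{thm:height} and~\ref{thm:smooth}). By a polarized dynamical system we mean an integral projective variety $X$, an ample line bundle $L$ and a morphism $f\colon X\to X$ with $f^*L\cong L^q$ for some $q\geq2$.

For $X=\bP^N$ both problems are well understood. The moduli space is affine. It was constructed by Silverman \cite{Si} for $N=1$, and by Petsche, Szpiro and Tepper \cite{PST} and Levy \cite{Le} in general. In \cite{PST} this is used to prove that an endomorphism of $\bP^N$ over the function field of a curve is isotrivial if and only if it has potential good reduction at every place. The authors ask how far this extends to other polarized systems, and they point out that complete families of abelian varieties violate the literal statement. The closest work on their question that we know is by Bhatnagar and Levy \cite{BL}. They consider a constant variety $X$ for which $\Aut(X,L)$ is reductive. They leave open the non-reductive case, which already occurs for the blow-up of $\bP^2$ in a point. Isotriviality criteria of another kind, in terms of rational points of small height, are due to Chatzidakis and Hrushovski \cite{CH} and to Gauthier and Vigny \cite{GV}.

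When $X$ varies, no general moduli space seems to have been available. One cannot begin with a moduli space for the pairs $(X,L)$. These pairs often have infinite automorphism groups, and even separated moduli spaces of polarized varieties need not be quasi-projective \cite{Ko}. Our main observation is that the graph of a high iterate of $f$ is nevertheless always stable (Proposition~\ref{prop:stable}). We deduce that the stack of all polarized dynamical systems has finite diagonal, and that each of its quasi-compact open substacks has a coarse moduli space which is quasi-projective over $\bZ$.

The invariants provided by stability can be estimated at every place of a global field. This leads to a height $h(X,L,f)\geq0$ which satisfies the Northcott property over number fields. Over function fields of any characteristic it vanishes exactly for isotrivial systems. We then determine when it vanishes for smooth families over complete complex curves. If the Euler number of $X$ is not zero, the theorem of \cite{PST} remains true: the system is isotrivial if and only if it has potentially smooth reduction everywhere. Here $X$ may vary and $\Aut(X,L)$ is arbitrary. For other smooth $X$ we show that the only further obstruction is the Albanese variety of a certain \'etale cover, provided that the fibers of its Albanese map have non-zero Euler number. This proviso always holds for surfaces. We do not remove it in general.

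Several of our tools have well-known models. Stability is checked with monomial bases, as in \cite{Gi}. The height is built from determinants of sections. Such determinants underlie the transfinite diameters in \cite{PST} and Looper's Green functions \cite{Lo}, and for abelian varieties the Arakelov degree of $H^0(X,L)$ is related to the Faltings height in \cite{Bo}. In the last section we use the trace map of an endomorphism, as do Kawakami and Totaro \cite{KT}, in an argument patterned on global $F$-regularity \cite{SS}. We also rely there on a structure theorem of Yoshikawa \cite{Yo}.

Section~\ref{sec:stab} verifies the numerical criterion. Section~\ref{sec:moduli} proves separatedness and constructs the moduli space. The height is introduced in Section~\ref{sec:height}, and Section~\ref{sec:smooth} treats smooth families. Routine facts on the stack are collected in an appendix.

\section{The numerical criterion for dynamical systems}\label{sec:stab}

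We fix an integer $q\geq2$. In this section we attach a point of a Grassmannian to a dynamical system and show that it is stable.

\subsection{The setup}

\begin{definition}
A \emph{dynamical system} over a scheme $S$ is a tuple $(X,L,f,\theta)$. Here $\pi\colon X\to S$ is flat, proper and of finite presentation, with geometrically integral fibers of positive dimension, $L$ is a $\pi$-ample line bundle, $f\colon X\to X$ is an $S$-morphism, and $\theta\colon f^*L\to L^q$ is an isomorphism. An isomorphism of systems is an isomorphism of the pairs $(X,L)$ compatible with $f$ and $\theta$. We write $\cD$ for the stack of dynamical systems.
\end{definition}

Multiplication by a unit $z$ on $L$ changes $\theta$ by $z^{q-1}$. So over an algebraically closed field the isomorphism class does not depend on $\theta$, and we usually omit $\theta$ from the notation. Over a field $f$ is finite, because $f^*L$ is ample, and hence surjective. Therefore
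\[
\varphi\colon H^0(X,L^j)\to H^0(X,L^{qj}),\qquad s\mapsto \theta^j(f^*s)
\]
defines an injective endomorphism of the integral domain $\bigoplus_jH^0(X,L^j)$.

\begin{definition}
A system over a field is \emph{well embedded} if $H^i(X,L^j)=0$ for all $i,j\geq1$ and $\Sym^jH^0(X,L)\to H^0(X,L^j)$ is surjective for all $j\geq1$. We let $\cD_P\subset\cD$ be the substack of systems whose fibers are well embedded with Hilbert polynomial $P$.
\end{definition}

Every system becomes well embedded when $L$ is replaced by a high power, and $\cD_P$ is an open substack of finite type over $\bZ$ (Proposition~\ref{prop:stack}). For the rest of this section we fix $P$ with $\cD_P\neq\emptyset$. We put $n=\deg P$ and $N+1=P(1)$, and write $V=H^0(X,L)$.

\subsection{Motivation: Spending degree without spending weight}

Give weights to a basis of $V$. Stability of $(X,L)$ would require a monomial basis of $H^0(X,L^d)$ of negative total weight, and there is no reason for one to exist. However, the section $\varphi^\ell(s)$ has degree $q^\ell$ and only carries the weight of $s$. So most of the degree $d$ can be filled at little cost. The remaining degree can be spent on a power of the section of lowest weight.

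\subsection{The Hilbert point of a system}

Choose $\ell\geq1$ such that $Q:=q^\ell\geq n(N+1)^3$, and put $c:=nQ+1$. For $a\geq c$ and $b\geq0$ we consider
\[
\mu_{a,b}\colon \Sym^aV\otimes V\otimes\Sym^bV\to H^0(X,L^{a+q+Qb}),\qquad s\otimes t\otimes u\mapsto s\cdot\varphi(t)\cdot\varphi^\ell(u).
\]

\begin{lemma}\label{lem:onto}
For every system in $\cD_P$ over a field, $\mu_{a,b}$ is surjective.
\end{lemma}
\begin{proof}
Let $j\in\{1,\ell\}$, $g=f^j$ and $m\geq c$. As $g$ is finite, for $1\leq i\leq n$ we have
\[
H^i(X,g_*L^m\otimes L^{-i})=H^i(X,L^{m-iq^j})=0.
\]
Thus $g_*L^m$ is $0$-regular with respect to $L$. By Mumford's theorem \cite[Theorem 1.8.5]{La}, the products $H^0(L^m)\cdot\varphi^j(\Sym^rV)$ span $H^0(L^{m+q^jr})$ for all $r\geq 0$. Apply this with $(j,m,r)=(1,a,1)$ and with $(j,m,r)=(\ell,a+q,b)$. Since $\Sym^aV\to H^0(L^a)$ is surjective, the claim follows.
\end{proof}

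From now on we take
\[
a:=c+(N+1)b,\qquad d:=a+q+Qb,\qquad \mu:=\mu_{a,b}.
\]
We assume $b$ to be so large that every subscheme of $\bP^N$ with Hilbert polynomial $P$ is cut out by forms of degree $a$. The \emph{Hilbert point} of the system is the point defined by $\mu$ in the Grassmannian of quotients of rank $P(d)$ of $\Sym^aV\otimes V\otimes\Sym^bV$.

\begin{lemma}\label{lem:determines}
Let $(X,L,f)$ and $(X',L',f')$ be systems in $\cD_P$ over an algebraically closed field. If some isomorphism $V\cong V'$ identifies their Hilbert points, then the systems are isomorphic.
\end{lemma}
\begin{proof}
Identify $V$ with $V'$, so that $\ker\mu=\ker\mu'$. The section ring is a domain and $\varphi$ is injective. Hence $s\in\Sym^aV$ vanishes on $X$ if and only if $\mu(s\otimes t\otimes u)=0$ for all $t,u$. This gives $X=X'$ in $\bP^N$, and $L=L'$.

Let $s_0,\dots,s_N$ be a basis of $V$. Choose $G_i\in\Sym^aV$ restricting to $s_0^{a-q}\varphi(s_i)$ on $X$. Then $(G_i\otimes s_j-G_j\otimes s_i)\otimes s_0^b$ lies in $\ker\mu$, hence in $\ker\mu'$. This says that $\varphi(s_i)\varphi'(s_j)=\varphi(s_j)\varphi'(s_i)$ for all $i,j$, so $f=f'$.
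\end{proof}

\subsection{Computing the weights}

\begin{proposition}[Stability]\label{prop:stable}
There is $b_0$, depending only on $P$, $q$ and $\ell$, with the following property. For $b\geq b_0$ the Hilbert point of every geometric point of $\cD_P$ is stable for the action of $\SL(V)$ and the Pl\"ucker embedding.
\end{proposition}
\begin{proof}
Let $s_0,\dots,s_N$ be a basis of $V$ with integer weights $w_0\leq\dots\leq w_N$ that have sum zero and are not all zero. Then $w_0<0<w_N\leq N|w_0|$. By the Hilbert--Mumford criterion \cite[Theorem 2.1]{GIT} it suffices to find monomials of negative total weight whose images under $\mu$ form a basis of $H^0(L^d)$.

Put $r=(N+1)b$. As $X$ is integral, the subspace $s_0^r\cdot H^0(L^{d-r})\subset H^0(L^d)$ has dimension $P(d-r)$. By Lemma~\ref{lem:onto} for $\mu_{c,b}$, it has a basis consisting of images of monomials $s_0^rm_1\otimes m_2\otimes m_3$, where the $m_i$ have degrees $c$, $1$ and $b$. Each of these has weight at most $rw_0+(c+1+b)w_N$. Complete them to a basis of $H^0(L^d)$ with arbitrary monomials, each of which has weight at most $(r+c+1+b)w_N$. With $\tau_b:=P(d-r)/P(d)$, the total weight $W$ satisfies
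\begin{align*}
\frac{W}{P(d)}&\leq (c+1+b)w_N+r\tau_bw_0+r(1-\tau_b)w_N\\
&\leq |w_0|\Big(N(c+1+b)+(N+1)b\big(N-(N+1)\tau_b\big)\Big).
\end{align*}
The last bracket depends neither on the system nor on the weights. As $b\to\infty$ we have $\tau_b\to\tau:=\big(Q/(Q+N+1)\big)^n$. So the bracket divided by $b$ tends to
\[
(N+1)^2(1-\tau)-1\leq\frac{n(N+1)^3}{Q+N+1}-1<0.
\]
Thus $W<0$ for all large $b$.
\end{proof}

\subsection{The invariants}

We fix $b\geq b_0$. Given bases $s$ of $V$ and $t$ of $H^0(L^d)$, let $p(s,t)$ be the vector of Pl\"ucker coordinates of $\mu$. Its entries are the determinants, with respect to $t$, of the images of $P(d)$ monomials in $s$.

We use Seshadri's theorems on reductive groups over $\bZ$ \cite{Ses}. For a representation of $\SL_{N+1}$ on a finite free $\bZ$-module, the ring of invariants is finitely generated. Its $\operatorname{Proj}$ receives a morphism from the semistable locus, and this morphism separates the stable orbits in every geometric fiber. Embedding the $\operatorname{Proj}$ in a projective space, we obtain invariant forms $I_0,\dots,I_l$ in the Pl\"ucker coordinates. They have integer coefficients and a common degree $e$, they have no common zero at a stable point, and they separate stable orbits.

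Over $\overline{\bQ}$ the group $\GL_{N+1}$ is generated by $\SL_{N+1}$ and the scalars. So we have the polynomial identity
\begin{equation}\label{eq:semi}
I_i(p(gs,t))=\det(g)^\kappa\, I_i(p(s,t))\quad\text{for }g\in\GL_{N+1},\qquad \kappa:=\frac{e(a+1+b)P(d)}{N+1}.
\end{equation}
In particular, every monomial occurring in $I_i$ has total degree $\kappa$ in each of $s_0,\dots,s_N$.

\begin{corollary}\label{cor:iota}
The forms $I_i$ define a morphism $\iota\colon\cD_P\to\bP^l_{\bZ}$ which is injective on isomorphism classes of geometric points. Every dynamical system over an algebraically closed field has only finitely many automorphisms.
\end{corollary}
\begin{proof}
For a family in $\cD_P$ the sheaves $\pi_*L^j$ with $j\geq1$ are locally free and commute with base change. Locally on the base we can therefore form $[I_0(p(s,t)):\dots:I_l(p(s,t))]$. By \eqref{eq:semi} and homogeneity this does not depend on $s$ and $t$, so it defines $\iota$. Injectivity follows from Proposition~\ref{prop:stable} and Lemma~\ref{lem:determines}.

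The automorphism group of a well embedded system is a subgroup of $\GL(V)$. Its image in $\PGL(V)$ fixes a stable point and is therefore finite. The scalars that it contains satisfy $z^{q-1}=1$. In general we pass from $L$ to $L^m$. The resulting homomorphism of automorphism groups has as its kernel a group of $m$-th roots of unity.
\end{proof}

\section{Separatedness and coarse moduli spaces}\label{sec:moduli}

We now show that $\cD$ is separated. The reason is that an integral model can be read off from the canonical metric. For endomorphisms of $\bP^N$ a similar uniqueness statement appears in \cite{PST}.

\subsection{Canonical metrics}

Let $(X,L,f,\theta)$ be a system over a field $K$ with a non-trivial absolute value $|\cdot|_v$. Let $\bC_v$ be the completion of an algebraic closure of $K_v$. A metric on $L$ is a family of norms on the lines $L_x$ for $x\in X(\bC_v)$. It is \emph{bounded} if the logarithm of its ratio to a metric induced by a projective embedding is bounded.

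There is a unique bounded metric for which $\theta$ is an isometry, the \emph{canonical metric} \cite[Theorem 2.2]{Zh}. Uniqueness holds because the logarithmic ratio $u$ of two such metrics is bounded and satisfies $u\circ f=qu$. We write $\|s\|_v$ for the supremum over $X(\bC_v)$ of the norm of a section $s$ of $L^j$. Then $\|\varphi(s)\|_v=\|s\|_v$.

Now let $v$ come from a discrete valuation ring $R\subset K$. A line bundle $E$ on a flat projective $R$-scheme $Y$ has a \emph{model metric}, in which local generators of $E$ have norm $1$.

\begin{lemma}\label{lem:model}
\begin{enumerate}
\item[\rm(1)] Suppose that the special fiber of $Y$ is geometrically reduced. Then a section of $E$ with non-zero restriction to the special fiber has supremum norm $1$.
\item[\rm(2)] For a dynamical system over $R$, the model metric is the canonical metric of the generic fiber, and
\[
H^0(X,L^j)=\{s\in H^0(X_K,L^j)\mid \|s\|_v\leq1\}.
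\]
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The norm is at most $1$ everywhere. The section is non-zero at some geometric closed point of the special fiber. By flatness this point is the reduction of a point of $Y(\bC_v)$, where the norm is $1$.

(2) The model metric is bounded, and $\theta$ is an isometry for it because $\theta$ is defined over $R$. Every non-zero section over $K$ is a power of a uniformizer times a section as in (1). This gives the description of $H^0(X,L^j)$.
\end{proof}

\subsection{Uniqueness of models}

\begin{proposition}\label{prop:sep}
The diagonal of $\cD$ is finite.
\end{proposition}
\begin{proof}
The diagonal is separated and of finite type by Proposition~\ref{prop:stack}, and it is quasi-finite by Corollary~\ref{cor:iota}. It remains to check the valuative criterion for properness.

Take two systems over a discrete valuation ring and an isomorphism of their generic fibers. It preserves the canonical metrics. By Lemma~\ref{lem:model} it identifies the two graded rings $\bigoplus_jH^0(X,L^j)$. As $L$ is ample, this ring determines $(X,L)$, so the isomorphism extends. The extension is compatible with $f$ and $\theta$, because this is true on the generic fiber and $X$ is flat and separated.
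\end{proof}

\subsection{Conclusion for the moduli problem}

\begin{theorem}\label{thm:moduli}
The stack $\cD$ of dynamical systems has a coarse moduli space $M$. It is a separated scheme, locally of finite type over $\bZ$, and every quasi-compact open subscheme of $M$ is quasi-projective over $\bZ$. In particular, the coarse moduli space of $\cD_P$ is quasi-projective over $\bZ$.
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:sep} and the Keel--Mori theorem \cite{KeM}, the coarse moduli space exists as a separated algebraic space, locally of finite type over $\bZ$. Let $U\subset M$ be a quasi-compact open subspace and $\cU\subset\cD$ its preimage. We may assume that the Hilbert polynomial is constant on $\cU$.

Choose $m$ such that both $L^m$ and $L^{m+1}$ are well embedded on all of $\cU$. Corollary~\ref{cor:iota} gives two morphisms from $\cU$ to projective spaces, and hence a morphism $U\to\bP^l\times\bP^{l'}$. We claim that it is quasi-finite.

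Fix a geometric point $(X,L,f)$ of $\cU$. Any point with the same image in $\bP^l$ is isomorphic to $(X,L\otimes E,f)$, for a line bundle $E$ with $E^m\cong\cO_X$. If the images in $\bP^{l'}$ agree as well, there is an automorphism $g$ of $X$ which commutes with $f$ and satisfies $g^*L^{m+1}\cong L^{m+1}\otimes E$. Then $g$ preserves $L^{m(m+1)}$, so it underlies an automorphism of the system $(X,L^{m(m+1)},f)$. By Corollary~\ref{cor:iota} there are only finitely many such $g$. As $g$ determines $E$, the claim follows.

By Zariski's main theorem, a separated quasi-finite morphism of algebraic spaces is quasi-affine. Thus $U$ is a scheme and carries an ample line bundle.
\end{proof}

\begin{remark}
Fix a polarized variety $(X,L)$ over an algebraically closed field. The systems whose underlying pair is $(X,L)$ form a locally closed substack of finite type in the corresponding base change of $\cD$. Its coarse moduli space is quasi-finite over $M$, hence quasi-projective. So the polarized endomorphisms of $(X,L)$ modulo $\Aut(X,L)$, which are the objects studied in \cite{BL}, have a quasi-projective moduli space even if $\Aut(X,L)$ is not reductive.
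\end{remark}

\section{A height that detects isotriviality}\label{sec:height}

Let $K_0$ be either $\bQ$ or the function field of a smooth projective curve $B$ over an algebraically closed field $k$. In the second case we put $|x|_v=\exp(-\ord_v x)$ for $v\in B(k)$. For a finite extension $K/K_0$ we use the absolute values extending those of $K_0$, with the usual weights $n_v=[K_v:(K_0)_v]/[K:K_0]$. These satisfy the product formula. We denote by $h_{\bP}$ the logarithmic Weil height on projective space.

A system over a function field $K$ is \emph{isotrivial} if over $\overline K$ it becomes isomorphic to the base change of a system over $k$.

\subsection{The definition}

Let $(X,L,f)$ be a well embedded system over $K$. A basis $s=(s_0,\dots,s_N)$ of $H^0(X,L)$ defines a non-zero section of $L^{\boxtimes(N+1)}$ on $X^{N+1}$ by
\[
\det s\,(x_0,\dots,x_N):=\det\big(s_i(x_j)\big)_{i,j}.
\]
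We measure it with the product of the canonical metrics.

\begin{definition}
The \emph{height} of the system is $h(X,L,f):=\sum_vn_v\log\|\det s\|_v$.
\end{definition}

\begin{lemma}\label{lem:h}
\begin{enumerate}
\item[\rm(1)] The sum is finite and depends only on the isomorphism class of the system over $\overline K$.
\item[\rm(2)] We have $h(X,L,f)\geq0$.
\item[\rm(3)] If the system is the generic fiber of a system $\pi\colon\cX\to B$, then $h(X,L,f)=-\deg\pi_*L$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that the system extends to the valuation ring of a finite place $v$, and that $s$ is a basis of the module of integral sections. The $s_i$ remain linearly independent on the special fiber, which is geometrically integral. So $\det s$ has non-zero reduction, and $\|\det s\|_v=1$ by Lemma~\ref{lem:model}. This applies to almost all $v$, so the sum is finite.

In the situation of (3), compare $s$ with a basis of the stalk of $\pi_*L$ at $v$. This gives $\log\|\det s\|_v=-\ord_v(s_0\wedge\dots\wedge s_N)$, and (3) follows.

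A change of basis multiplies $\det s$ by an element of $K^*$. Replacing $\theta$ by $z\theta$ with $z\in K^*$ multiplies the canonical metric by a fixed power of $|z|_v$. By the product formula neither affects the sum. Neither does a finite extension of $K$. This proves (1).

For $x\in X(K)$ and $0\neq\sigma\in L_x$, the canonical height $\hat h(x)=-\sum_vn_v\log\|\sigma\|_v$ satisfies $\hat h(f(x))=q\hat h(x)$. So it vanishes at periodic points, and these are Zariski dense in $X_{\overline K}$ by \cite[Theorem 5.1]{Fa}. After extending $K$ we can choose periodic points $x_0,\dots,x_N\in X(K)$ with $\det s\,(x_0,\dots,x_N)\neq0$. Evaluating there gives $h(X,L,f)\geq-\sum_j\hat h(x_j)=0$.
\end{proof}

\subsection{Estimating the invariants}

\begin{proposition}\label{prop:estimate}
There is a constant $C$, equal to $0$ in the function field case, such that every $(X,L,f)\in\cD_P(\overline{K}_0)$ satisfies
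\[
h_{\bP}\big(\iota(X,L,f)\big)\leq\kappa\, h(X,L,f)+C.
\]
\end{proposition}
\begin{proof}
Let the system be defined over $K$, and choose bases $s$ of $V$ and $t$ of $H^0(L^d)$. We claim that for all $v$ and $i$
\begin{equation}\label{eq:local}
|I_i(p(s,t))|_v\cdot\|\det t\|_v^e\leq C_v\|\det s\|_v^\kappa.
\end{equation}
Here $C_v=1$ if $v$ is non-archimedean, and otherwise $C_v$ is a constant depending only on the forms $I_i$ and on $P(d)$. Taking the maximum over $i$ and summing over $v$ then gives
\[
h_{\bP}\big(\iota(X,L,f)\big)+e\,h(X,L^d,f)\leq\kappa\,h(X,L,f)+C.
\]
Since $h(X,L^d,f)\geq0$, this implies the proposition.

By \eqref{eq:semi}, the inequality \eqref{eq:local} is unchanged if $s$ is replaced by any basis of $V\otimes\bC_v$. Given $\varepsilon>0$, choose $x=(x_0,\dots,x_N)$ with $\|\det s\|_v\leq(1+\varepsilon)\|\det s\,(x)\|_v$. Change the basis so that $s_i(x_j)=0$ for $i\neq j$. If $x_i$ is replaced by an arbitrary point $y$, the determinant becomes $s_i(y)\prod_{j\neq i}s_j(x_j)$. Hence $\|s_i\|_v\leq(1+\varepsilon)\|s_i(x_i)\|_v$, and so
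\begin{equation}\label{eq:fekete}
\prod_i\|s_i\|_v\leq(1+\varepsilon)^{N+1}\|\det s\|_v.
\end{equation}

Let $p_S$ be the Pl\"ucker coordinate given by a set $S$ of $P(d)$ monomials, of total degree $\alpha_i$ in $s_i$. The determinant section formed from the $\mu(u)$ with $u\in S$ equals $p_S\det t$. Expand this determinant, and use that $\varphi$ preserves norms. We find
\[
|p_S|_v\cdot\|\det t\|_v\leq C_v'\prod_i\|s_i\|_v^{\alpha_i},
\]
where $C_v'=1$ for non-archimedean $v$ and $C_v'=P(d)!$ otherwise. The form $I_i$ has integer coefficients, and each of its monomials has total degree $\kappa$ in every $s_j$. So the left side of \eqref{eq:local} is at most $C_v\prod_j\|s_j\|_v^\kappa$. Now apply \eqref{eq:fekete} and let $\varepsilon\to0$.
\end{proof}

\subsection{Conclusion for heights}

\begin{theorem}\label{thm:height}
\begin{enumerate}
\item[\rm(1)] For every $C>0$, only finitely many isomorphism classes in $\cD_P(\overline{\bQ})$ have height at most $C$ and can be defined over a number field of degree at most $C$.
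\item[\rm(2)] A well embedded dynamical system over the function field of a curve, in any characteristic, is isotrivial if and only if its height is zero.
\end{enumerate}
\end{theorem}
\begin{proof}
Part (1) follows from Proposition~\ref{prop:estimate}, Northcott's theorem for $\bP^l$ and the injectivity of $\iota$.

An isotrivial system has height zero by Lemma~\ref{lem:h}. Conversely, if the height is zero, then $y=\iota(X,L,f)$ has Weil height zero, so $y\in\bP^l(k)$. The fiber of $\iota$ over $y$ is a non-empty stack of finite type over $k$, and therefore has a $k$-point. By the injectivity of $\iota$, the base change of this point to $\overline K$ is isomorphic to $(X,L,f)$.
\end{proof}

\begin{corollary}\label{cor:degree}
For a family $\pi\colon\cX\to B$ in $\cD_P$ over a smooth projective curve we have $\deg\pi_*L\leq0$. Equality holds if and only if the generic fiber is isotrivial.
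\end{corollary}

\subsection{Good reduction}\label{sec:glue}

A system over $K=k(B)$ has \emph{potential good reduction} at $v$ if, over some finite extension of $K$, it extends to a system over the valuation ring of a place above $v$. If this model can be chosen smooth, we speak of \emph{potentially smooth reduction}.

Suppose that one of these conditions holds at all places. The system spreads out over a dense open subset of $B$. Choose a finite Galois extension over which models exist for the finitely many remaining places. By conjugation we get models at all places above them. These spread out to Zariski neighborhoods and can be glued. So after a finite base change the system extends to a family over the complete curve, which is smooth in the second case.

\begin{example}
For an endomorphism of $\bP^N$ with potential good reduction everywhere in the sense of \cite{PST}, we obtain a family $\cX=\bP(\pi_*L)$. As $f$ has degree $q^N$, the intersection number $(L^{N+1})$ satisfies $q^{N+1}(L^{N+1})=q^N(L^{N+1})$. Hence $\deg\pi_*L=(L^{N+1})=0$, and Corollary~\ref{cor:degree} recovers the theorem of \cite{PST} for $q\geq2$.
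\end{example}

\section{Smooth families over complete curves}\label{sec:smooth}

From now on $k=\bC$. We first turn Corollary~\ref{cor:degree} into a condition on the relative canonical class. We then verify this condition by computing with the Euler class.

\subsection{The setup}

Let $\pi\colon\cX\to B$ be a smooth dynamical system of relative dimension $n$ over a smooth projective curve. We write $T=T_{\cX/B}$ and $\omega=\det T^\vee$. We let $X$ denote a closed fiber, $F$ its class in $H^2(\cX,\bR)$, and $\chi(X)$ its topological Euler number. The map $f$ has degree $q^n$, both on $X$ and on $\cX$.

We recall an observation of Serre \cite{Se}. The maps $q^{-i/2}f^*$ on the spaces $H^i(X,\bC)$ form an algebra automorphism which fixes $c_1(L)$ and respects Hodge types. By the Hodge--Riemann relations it is unitary for a positive definite Hermitian form. In particular the eigenvalues of $f^*$ on $H^i(X,\bC)$ have absolute value $q^{i/2}$.

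Applying this to the Leray filtration, we obtain an $f^*$-stable decomposition
\[
H^2(\cX,\bR)=\bR F\oplus U_1\oplus U_2,
\]
where the eigenvalues on $U_j$ have absolute value $q^{j/2}$. Restriction to $X$ is zero on $U_1$ and injective on $U_2$. So $q^{-1}f^*$ is an isometry of $U_2$ for a suitable scalar product. The N\'eron--Severi space is $f^*$-stable and therefore inherits the decomposition. Note that $L\in U_2$.

Since $1$ is not an eigenvalue on $U_1\oplus U_2$, we have:
\begin{equation}\label{eq:inv}
\text{every $f^*$-invariant linear form on $H^2(\cX,\bR)$ vanishes on $U_1\oplus U_2$.}
\end{equation}
The form $D\mapsto D\cdot L^n$ is invariant and positive on $F$. So its kernel is $U_1\oplus U_2$, and every invariant form is a multiple of it.

\subsection{A criterion in terms of the canonical class}

The following lemma is a case of Mourougane's semipositivity theorem \cite{Mo}. We recall the proof, which uses Viehweg's fiber product trick.

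\begin{lemma}\label{lem:semipos}
If $D$ is a nef and $\pi$-ample line bundle on $\cX$, then $E=\pi_*(\omega\otimes D)$ is nef.
\end{lemma}
\begin{proof}
On the $m$-fold fiber product of $\cX$ over $B$, the bundle $D^{\boxtimes m}$ is nef and relatively ample. It becomes ample after adding a fiber. By Kodaira vanishing, $H^1(B,E^{\otimes m}\otimes\omega_B(y))=0$ for $y\in B$. The same then holds for every quotient bundle $E'$ in place of $E$. Riemann--Roch for large $m$ gives $\deg E'\geq0$. So $E$ is nef by \cite[Theorem 6.4.15]{La}.
\end{proof}

\begin{proposition}\label{prop:CM}
If $\omega\cdot L^n=0$, then the generic fiber of $\pi$ is an isotrivial system.
\end{proposition}
\begin{proof}
We write divisor classes additively. First, every $\pi$-ample class $D\in U_2$ is nef. Indeed, $D+tF$ is ample for some $t$. As $q^{-1}f^*$ is an isometry of $U_2$, the ample classes
\[
q^{-j}(f^j)^*(D+tF)=(q^{-1}f^*)^jD+tq^{-j}F
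\]
converge to $D$ along a subsequence. In particular $L$ is nef and $L+F$ is ample.

By assumption $\omega=\omega_1+\omega_2$ with $\omega_j\in U_j$. We claim that $\omega_1=0$. For large $m$ the bundle $\omega+mL$ is relatively generated, so it is nef by Lemma~\ref{lem:semipos}. As $f$ is surjective, the classes
\[
(f^*)^{-j}\omega_1+(f^*)^{-j}(\omega_2+mL)
\]
are nef as well. The second summand has norm $O(q^{-j})$. If $\omega_1\neq0$, the first has norm at least $q^{-3j/4}$ for large $j$. Normalizing and passing to a limit, we get a non-zero nef class $D\in U_1$. But
\[
D\cdot(L+F)^n=D\cdot L^n+n\,D|_X\cdot L^{n-1}=0,
\]
which is impossible because $L+F$ is ample. This proves the claim.

For large $m$ the class $mL-\omega$ is therefore $\pi$-ample and lies in $U_2$, so it is nef. Lemma~\ref{lem:semipos} gives $\deg\pi_*L^m\geq0$. By Corollary~\ref{cor:degree}, the generic fiber with the polarization $L^m$ is isotrivial. On a variety over $\bC$, the $m$-th roots of a line bundle form a finite subscheme of the Picard scheme. So $L$ is constant as well.
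\end{proof}

\subsection{Rigidity of varieties with non-zero Euler number}

A projective variety $X$ is \emph{of Fano type} if there is an effective $\bQ$-divisor $\Delta$ such that $(X,\Delta)$ is klt and $-(K_X+\Delta)$ is ample. We need the following case of Yoshikawa's theorem \cite[Theorems 1.3 and 1.5]{Yo}.

\begin{theorem}[Yoshikawa]\label{thm:yoshikawa}
Let $(X,L,f)$ be a smooth dynamical system over an algebraically closed field of characteristic $0$. There is a connected finite \'etale cover $\widetilde X\to X$ to which an iterate of $f$ lifts, such that the Albanese map $\widetilde X\to A$ is surjective with connected fibers and its general fiber is of Fano type.
\end{theorem}

The cover in \cite{Yo} is \'etale in codimension one. It is \'etale here by purity of the branch locus.

\begin{lemma}\label{lem:fano}
If $(X,L,f)$ is a smooth system over $\bC$ with $\chi(X)\neq0$, then $X$ is of Fano type.
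\end{lemma}
\begin{proof}
We first show that $b_1(X)=0$. Let $X_j\to X$ be the covering that corresponds to the image of $\pi_1(X)$ under $f^j$. Then $f^j$ lifts to a surjection $X\to X_j$. So the covering is finite, and the Betti numbers of $X_j$ are bounded by those of $X$. Its degree is at least $|\det(f^{j*}|H^1(X,\bR))|=q^{jb_1(X)/2}$. Therefore
\[
q^{jb_1(X)/2}\,|\chi(X)|\leq|\chi(X_j)|\leq\sum_ib_i(X)
\]
for all $j$, which forces $b_1(X)=0$.

The same argument applies to the cover $\widetilde X$ of Theorem~\ref{thm:yoshikawa}, with the pull-back of $L$ and the lifted iterate. So $A$ is a point and $\widetilde X$ is of Fano type. By Kawamata--Viehweg vanishing, $\chi(\widetilde X,\cO)=1$. This number is divisible by the degree of the cover, so $\widetilde X=X$.
\end{proof}

\begin{proposition}\label{prop:KS}
If the fiber $X$ of $\pi$ is of Fano type, then its Kodaira--Spencer class $\xi\in H^1(X,T_X)$ vanishes.
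\end{proposition}
\begin{proof}
Let $g=f^j$, put $\cR=\omega_X\otimes g^*\omega_X^{-1}$, and let $J=\det(dg)\in H^0(X,\cR)$. We will show that multiplication by $J$ detects $\xi$, and that it kills all of $H^1(X,T_X)$ when $j$ is large.

Since $g$ extends to an endomorphism of $\cX$ over $B$, we have $dg(\xi)=g^*\xi$ in $H^1(X,g^*T_X)$. So $dg$ maps $J\xi\in H^1(X,T_X\otimes\cR)$ to
\[
J\cdot g^*\xi\in H^1(X,g^*T_X\otimes\cR)=H^1(X,T_X\otimes g_*\cR).
\]
The trace $g_*\omega_X\to\omega_X$ induces a map $g_*\cR\to\cO_X$ which sends $J$ to $\deg g$. It therefore sends $J\cdot g^*\xi$ to $(\deg g)\xi$. Hence it suffices to prove that $J\xi=0$.

Choose a very ample $H$ with $H^1(X,T_X\otimes H)=0$, and a klt pair $(X,\Delta)$ with $D=-(K_X+\Delta)$ ample. For some $\varepsilon>0$ the class $D-\varepsilon L$ is ample, and hence so is $g^*D-\varepsilon q^jL$. We take $j$ so large that $g^*D-(n+1)H$ is ample.

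Let $\cJ$ be the multiplier ideal of $g^*\Delta$, and put $\cF=\cR\otimes\cJ$. The class of $\cR$ is $K_X+g^*\Delta+g^*D$. So Nadel vanishing \cite[Theorem 9.4.8]{La} gives $H^i(X,\cF\otimes H^{-1-i})=0$ for $1\leq i\leq n$. Thus $\cF\otimes H^{-1}$ is $0$-regular with respect to $H$, and the multiplication map
\[
H^0(X,H)\otimes H^0(X,\cF\otimes H^{-1})\to H^0(X,\cF)
\]
is surjective.

Next, $K_X+g^*\Delta-\operatorname{div}J=g^*(K_X+\Delta)$. By \cite[Proposition 5.20]{KoM}, all discrepancies of $(X,g^*\Delta-\operatorname{div}J)$ are greater than $-1$. By the definition of the multiplier ideal, this means that $J\in H^0(X,\cF)$. We can therefore write $J=\sum_is_iu_i$ with $s_i\in H^0(H)$ and $u_i\in H^0(\cR\otimes H^{-1})$. Each $s_i\xi$ lies in $H^1(X,T_X\otimes H)=0$, so $J\xi=0$.
\end{proof}

\subsection{The Euler class}

The next argument is modeled on the decomposition of the diagonal of an abelian scheme in \cite{DM}.

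\begin{lemma}\label{lem:euler}
We have $f^*c_n(T)=q^nc_n(T)$ in $H^{2n}(\cX,\bR)$.
\end{lemma}
\begin{proof}
On $\cX\times_B\cX$, the maps $f_1=f\times\id$ and $f_2=\id\times f$ are finite and flat of degree $q^n$. Let $\delta$ be the class of the diagonal. Both $f_1^*\delta$ and $f_{2*}\delta$ are the class of the graph of $f$. We have $f_{2*}f_2^*=q^n$, and the cohomology is finite dimensional, so also $f_2^*f_{2*}=q^n$. Thus $(f\times f)^*\delta=f_2^*f_{2*}\delta=q^n\delta$. Now restrict to the diagonal, where $\delta$ becomes $c_n(T)$.
\end{proof}

\begin{proposition}\label{prop:chi}
If $\chi(X)\neq0$, then $\omega\cdot L^n=0$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:fano} and Proposition~\ref{prop:KS}, the Kodaira--Spencer classes of all fibers vanish. The maps that the Gauss--Manin connection induces between the graded pieces of the Hodge filtration are cup products with these classes \cite[Chapter 10]{Vo}. So the Hodge filtration is flat. Hence all the bundles $R^j\pi_*\Omega^p_{\cX/B}$ carry holomorphic connections and have degree $0$.

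We use a standard identity, compare \cite{LW}. If $x_1,\dots,x_n$ are the Chern roots of $T$, then
\[
\sum_p(-y)^p\ch(\Omega^p_{\cX/B})\td(T)=\prod_i\frac{x_i(1-ye^{-x_i})}{1-e^{-x_i}}.
\]
The derivative at $y=1$ is $-\sum_i\frac{x_i}{e^{x_i}-1}\prod_{j\neq i}x_j$, whose part of degree $n+1$ is $-\frac1{12}c_1(T)c_n(T)$. So Grothendieck--Riemann--Roch gives
\[
\omega\cdot c_n(T)=12\sum_{p,j}(-1)^{p+j}p\,\deg R^j\pi_*\Omega^p_{\cX/B}=0.
\]

By Lemma~\ref{lem:euler}, the linear form $D\mapsto D\cdot c_n(T)$ is $f^*$-invariant. Its value on $F$ is $\chi(X)\neq0$. By \eqref{eq:inv} it is a non-zero multiple of $D\mapsto D\cdot L^n$. Thus $\omega\cdot L^n=0$.
\end{proof}

\subsection{Conclusion for smooth systems}

\begin{theorem}\label{thm:smooth}
Let $K$ be the function field of a complex curve, and let $(X,L,f)$ be a dynamical system over $K$ with $X$ smooth.
\begin{enumerate}
\item[\rm(1)] Suppose that $X$ has non-zero Euler number. Then the system is isotrivial if and only if it has potentially smooth reduction at every place.
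\item[\rm(2)] More generally, let $\widetilde X\to A$ be given by Theorem~\ref{thm:yoshikawa} for $X_{\overline K}$, and suppose that its general fiber has non-zero Euler number. Then the system is isotrivial if and only if it has potentially smooth reduction at every place and $A$ is defined over $\bC$.
\end{enumerate}
\end{theorem}
\begin{proof}
The conditions are necessary, because \'etale covers of a constant variety are constant, and so are their Albanese varieties. Conversely, by Section~\ref{sec:glue} we may assume that the system extends to a smooth family $\cX\to B$. By Proposition~\ref{prop:CM} it suffices to show that $\omega\cdot L^n=0$. In case (1) this is Proposition~\ref{prop:chi}.

Consider case (2). By Abhyankar's lemma and purity, after a finite base change $\widetilde X$ extends to a finite \'etale cover of $\cX$. This cover is the normalization of $\cX$ in $\widetilde X$, so the lifted iterate of $f$ extends to it. The vanishing of $\omega\cdot L^n$ is not affected by these operations. We may therefore assume that $\widetilde X=X$, replacing $q$ by a power.

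Write $A=A_0\times_{\bC}\overline K$ for a complex abelian variety $A_0$. The map induced by $f$ on $A$ is a translate of a homomorphism $\psi$, and $\psi$ is defined over $\bC$. The eigenvalues of $\psi$ on $H^1(A_0,\bC)$ have absolute value $\sqrt q>1$. So $\psi$ and $\psi-1$ are isogenies. In particular the induced map has a fixed point, which we take as the origin. Rational maps from smooth varieties to abelian varieties are morphisms. After a further finite base change we thus have a surjective $B$-morphism with connected fibers
\[
\alpha\colon\cX\to A_0\times B,\qquad \alpha\circ f=\psi\circ\alpha,
\]
where we write $\psi$ also for $\psi\times\id$.

We claim that $\alpha$ is smooth. The base change of $\alpha$ along the \'etale map $\psi$ has a smooth and connected total space. The map $(f,\alpha)$ from $\cX$ to this space is finite, and hence surjective. This says that $f$ maps $\alpha^{-1}(z)$ onto $\alpha^{-1}(\psi(z))$ for every $z$. By the chain rule, $\psi(z)$ is a regular value of $\alpha$ whenever $z$ is. So the closed set $Z$ of critical values satisfies $\psi^{-1}(Z)\subset Z$. As $\psi$ is expanding, the iterated preimages of any point are dense in $A_0$. If $Z$ met some $A_0\times\{y\}$, it would therefore contain it. This contradicts generic smoothness for the fiber of $\cX$ over $y$. So $Z$ is empty.

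Thus $\cY=\alpha^{-1}(\{0\}\times B)$ is smooth over $B$ with connected fibers, say of dimension $m$. It is preserved by $f$, and $\omega|_{\cY}\cong\omega_{\cY/B}$. The linear form
\[
D\mapsto (D|_{\cY})\cdot(L|_{\cY})^m
\]
on $H^2(\cX,\bR)$ is $f^*$-invariant and positive on $F$. It vanishes on $\omega$. This is clear if $m=0$, and otherwise it is Proposition~\ref{prop:chi} for $\cY$. By \eqref{eq:inv} we conclude that $\omega\cdot L^n=0$.
\end{proof}

\begin{remark}
Part (1) applies to all smooth toric varieties, and in particular to the blow-up of $\bP^2$ considered in \cite{BL}. The example of abelian varieties in \cite{PST} shows that its hypothesis cannot be dropped.

The hypothesis of (2) holds when the fibers of $\widetilde X\to A$ have dimension at most two, since they are then rational. This covers all surfaces, and all threefolds that are not rationally connected. It also holds when the fibers are toric. Whether the cover can always be chosen in this way is asked in \cite[Question 1.2]{Yo}. For fibers of Euler number zero, for singular models and in positive characteristic, we only have the numerical criterion of Theorem~\ref{thm:height}, supplemented by Proposition~\ref{prop:CM} for smooth complex families.
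\end{remark}

\section{Appendix: Generalities on the stack $\cD$}

\begin{proposition}\label{prop:stack}
\begin{enumerate}
\item[\rm(1)] The stack $\cD$ is algebraic and locally of finite type over $\bZ$. Its diagonal is separated and of finite type.
\item[\rm(2)] The substack $\cD_P$ is open and of finite type over $\bZ$.
\item[\rm(3)] If $\cU\subset\cD$ is a quasi-compact open substack, then for all large $m$ the system $(X,L^m,f)$ is well embedded at every point of $\cU$.
\end{enumerate}
\end{proposition}
\begin{proof}
The stack of polarized proper flat schemes has the properties in (1), see \cite[Tags 0D4X and 0DPS]{St}. Having geometrically integral fibers of positive dimension is an open condition. The datum $f$ is a point of a scheme of morphisms, and $\theta$ is a point of a scheme of isomorphisms of line bundles. Both schemes are separated and locally of finite presentation. This gives (1).

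For (2) and (3), consider a family over a noetherian affine base. By Serre vanishing and base change, the higher cohomology of $L^j$ vanishes on all fibers for large $j$. The finitely many remaining vanishing conditions are open. Where they hold, the sheaves $\pi_*L^j$ are locally free and commute with base change. The algebra $\bigoplus_j\pi_*L^j$ is finitely generated, so generation in degree one amounts to finitely many surjectivity conditions, which are open too. A point of $\cD_P$ together with a basis of $V$ is determined by a point of the Hilbert scheme of $\bP^N$ and the $N+1$ sections $\varphi(s_i)$ of $\cO_X(q)$. So $\cD_P$ is of finite type.

Finally, $\pi_*L^i\otimes\pi_*L^j\to\pi_*L^{i+j}$ is surjective for all large $i$ and $j$. This is the relative form of \cite[Example 1.2.22]{La}. Together with Serre vanishing it gives (3).
\end{proof}

\begin{thebibliography}{99}

\bibitem{BL} A.~Bhatnagar and A.~Levy, \emph{Isotriviality and the space of morphisms on projective varieties}, arXiv:1303.6646.

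\bibitem{Bo} J.-B.~Bost, \emph{P\'eriodes et isog\'enies des vari\'et\'es ab\'eliennes sur les corps de nombres}, S\'eminaire Bourbaki, exp.~795, Ast\'erisque 237 (1996).

\bibitem{CH} Z.~Chatzidakis and E.~Hrushovski, \emph{Difference fields and descent in algebraic dynamics I}, J. Inst. Math. Jussieu 7 (2008).

\bibitem{DM} C.~Deninger and J.~Murre, \emph{Motivic decomposition of abelian schemes and the Fourier transform}, J. Reine Angew. Math. 422 (1991).

\bibitem{Fa} N.~Fakhruddin, \emph{Questions on self maps of algebraic varieties}, J. Ramanujan Math. Soc. 18 (2003).

\bibitem{GV} T.~Gauthier and G.~Vigny, \emph{The geometric dynamical Northcott and Bogomolov properties}, arXiv:1912.07907.

\bibitem{Gi} D.~Gieseker, \emph{Global moduli for surfaces of general type}, Invent. Math. 43 (1977).

\bibitem{KT} T.~Kawakami and B.~Totaro, \emph{Endomorphisms of varieties and Bott vanishing}, J. Algebraic Geom. 34 (2025).

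\bibitem{KeM} S.~Keel and S.~Mori, \emph{Quotients by groupoids}, Ann. of Math. 145 (1997).

\bibitem{Ko} J.~Koll\'ar, \emph{Non-quasi-projective moduli spaces}, Ann. of Math. 164 (2006).

\bibitem{KoM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem{La} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.

\bibitem{Le} A.~Levy, \emph{The space of morphisms on projective space}, Acta Arith. 146 (2011).

\bibitem{LW} A.~Libgober and J.~Wood, \emph{Uniqueness of the complex structure on K\"ahler manifolds of certain homotopy types}, J. Differential Geom. 32 (1990).

\bibitem{Lo} N.~Looper, \emph{Arakelov--Green's functions for dynamical systems on projective varieties}, arXiv:2404.06981.

\bibitem{Mo} C.~Mourougane, \emph{Images directes de fibr\'es en droites adjoints}, Publ. Res. Inst. Math. Sci. 33 (1997).

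\bibitem{GIT} D.~Mumford, J.~Fogarty and F.~Kirwan, \emph{Geometric invariant theory}, third edition, Springer, 1994.

\bibitem{PST} C.~Petsche, L.~Szpiro and M.~Tepper, \emph{Isotriviality is equivalent to potential good reduction for endomorphisms of $\bP^N$ over function fields}, J. Algebra 322 (2009).

\bibitem{SS} K.~Schwede and K.~Smith, \emph{Globally $F$-regular and log Fano varieties}, Adv. Math. 224 (2010).

\bibitem{Se} J.-P.~Serre, \emph{Analogues k\"ahl\'eriens de certaines conjectures de Weil}, Ann. of Math. 71 (1960).

\bibitem{Ses} C.~S.~Seshadri, \emph{Geometric reductivity over arbitrary base}, Adv. Math. 26 (1977).

\bibitem{Si} J.~Silverman, \emph{The space of rational maps on $\bP^1$}, Duke Math. J. 94 (1998).

\bibitem{St} The Stacks Project Authors, \emph{The Stacks Project}.

\bibitem{Vo} C.~Voisin, \emph{Hodge theory and complex algebraic geometry I}, Cambridge University Press, 2002.

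\bibitem{Yo} S.~Yoshikawa, \emph{Structure of Fano fibrations of varieties admitting an int-amplified endomorphism}, Adv. Math. 391 (2021). Numbering as in arXiv:2002.01257.

\bibitem{Zh} S.~Zhang, \emph{Small points and adelic metrics}, J. Algebraic Geom. 4 (1995).

\end{thebibliography}

\end{document}
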